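# Genus one Gopakumar–Vafa integrality beyond dimension four

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture of Pandharipande and Zinger that the genus one Gopakumar–Vafa type invariants of every Calabi–Yau 5-fold are integers. In every dimension, we prove that the exponential of the genus one Gromov–Witten potential of a Calabi–Yau manifold is an infinite product with exponents in $\frac1{24}\mathbb Z$. The fractional parts of the exponents are given by a universal formula in genus zero invariants, which we make explicit in dimension five.

## 1. Introduction

A Calabi–Yau $n$-fold is here a smooth complex projective variety $X$ with $c_1(X)=0$ in $H^2(X,\mathbb Q)$. For a nonzero effective class $\beta\in H_2(X,\mathbb Z)$, let $N_\beta$ be the degree of $[\overline M_{1,0}(X,\beta)]^{\rm vir}$. Let $\langle\gamma_1,\dots,\gamma_m\rangle_\beta$ denote the primary genus zero invariants. The genus zero Gopakumar–Vafa (GV) invariants are defined by
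$$\langle\gamma_1,\dots,\gamma_m\rangle_\beta=\sum_{k\beta'=\beta}k^{m-3}\,n_{0,\beta'}(\gamma_1,\dots,\gamma_m).$$
For $n\ge4$, the Gromov–Witten invariants of genus at least two vanish.

Klemm and Pandharipande [KP] speculated that, in every dimension, a universal transformation expresses Gromov–Witten theory in terms of integers. In genus one the transformation takes the form
$$\sum_\beta N_\beta Q^\beta=\sum_\beta n_{1,\beta}\sum_{k\ge1}\frac{\sigma(k)}kQ^{k\beta}-\frac1{24}\sum_\beta C_\beta\log(1-Q^\beta),\tag{1}$$
where $\sigma(k)=\sum_{j\mid k}j$ and $C_\beta$ is a genus zero quantity. For $n=3$ one has $C_\beta=2n_{0,\beta}$. For $n=4$ [KP] and $n=5$ [PZ], $C_\beta$ is defined by recursions for meeting numbers of rational curves. If the rational curves of class $\beta$ form an ideal family $M_\beta$, it equals $\int_{M_\beta}c_1$ for $n=4$ and $\int_{M_\beta}(2c_2-c_1^2)$ for $n=5$.

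Formula (1) then defines the rational numbers $n_{1,\beta}$. The basic problem is to prove that they are integers. It is the problem behind the conjectural sheaf-theoretic formula of Cao and Toda [CT] for $n=4$.

### Previous results

- Ionel and Parker [IP] proved integrality for $n=3$ in all genera, and for all $n$ in genus zero. Chou and Lee [CL] and Chou [Ch] gave K-theoretic proofs in genus zero.
- For $n=4$, Karpov and Thimm [KT] recently proved $n_{1,\beta}\in\mathbb Z$. They extend Pardon's method [Pa] and deduce integrality from a correspondence with stable pairs on fourfolds.
- For $n=5$, integrality is Conjecture 1 of Pandharipande and Zinger [PZ]. To my knowledge, it had only been checked in examples [PZ, Hu].
- For $n\ge6$, I know of no general integrality theorem in genus one. The problem is raised in [KP, PZ].

### New results

**Theorem A.** *The Pandharipande–Zinger conjecture holds: for every Calabi–Yau 5-fold and every $\beta$, the number $n_{1,\beta}$ is an integer.*

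Define $r_\beta$ and $R_\beta$ by
$$\exp\Big(\sum_\beta N_\beta Q^\beta\Big)=\prod_\beta(1-Q^\beta)^{-r_\beta},\qquad R_\beta=\sum_{k\beta'=\beta}k\,r_{\beta'}.$$
Let $\mathbb E$ be the Hodge line bundle and $\mathcal O^{\rm vir}$ the virtual structure sheaf [Le].

**Theorem B.** *Let $X$ be a Calabi–Yau manifold of any dimension $n$.*

*(a) We have*
$$24R_\beta=\chi\Big(\overline M_{1,0}(X,\beta),\ \mathcal O^{\rm vir}\otimes(1+\mathbb E+\mathbb E^2+\mathbb E^3)(1+\mathbb E+\dots+\mathbb E^5)\Big).$$
*In particular $24r_\beta\in\mathbb Z$, and $\exp(24\sum N_\beta Q^\beta)$ has integer coefficients.*

*(b) There is a universal expression $\mathsf T$ in genus zero invariants (Section 2.2), depending only on $n$, such that*
$$\chi\big(\overline M_{1,0}(X,\beta),\mathcal O^{\rm vir}\big)=R_\beta+\mathsf T_\beta .$$
*Consequently (1) holds with integers $n_{1,\beta}$, for a universal integer-valued genus zero expression $C$.*

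**Theorem C.** *For every Calabi–Yau 5-fold, $r_\beta+\frac18n_{0,\beta}(c_2(X),c_2(X))\in\mathbb Z$. Equivalently,*
$$\exp\sum_\beta\Big(N_\beta+\tfrac18\langle c_2(X),c_2(X)\rangle_\beta\Big)Q^\beta$$
*has integer coefficients.*

Theorem C involves no meeting numbers. It agrees with the M-theory expectation that $r_\beta$ is an $\hat A$-genus [NO, BS, GPS], which becomes an index after the shift of the flux by $c_2/2$ [Wi].

The constant 24 is optimal. For lines on the quintic threefold, $r=2875/12$. For lines on the septic fivefold,
$$n_0(c_2,c_2)=21^2\int_{G(2,7)}c_8(\mathrm{Sym}^7S^\vee)\,\sigma_1^2 .$$
This is odd, because $c_8\equiv\sigma_{1,1}^4 \pmod 2$. So $r$ has denominator 8 in that case.

For $n\ge6$, the integers in Theorem B(b) are not claimed to be enumerative; see Section 6. We also do not prove the $\mathrm{DT}_4$ identity conjectured in [CT].

### Method

We apply the virtual Kawasaki formula to moduli spaces of stable maps, as in [GT, Gi, CL]. In genus one, automorphisms with a genus one quotient contribute exactly $R_\beta$. The others contribute a universal genus zero expression.

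We never compute that expression. Instead we prove a transfer theorem: a universal expression which is suitably integral on some explicit models is integral on every Calabi–Yau 5-fold. Determining a universal formula from examples is a familiar idea, used over $\mathbb Q$ in [Pa, KT]. Here we carry it out over $\mathbb Z$.

The main external inputs are the virtual Kawasaki formula [To, RS], Oprea's theorem on tautological classes [Op], and the computation of [PZ] in ideal geometry. Each is stated where it is used.

## 2. Universal expressions

### 2.1. Data

A *datum* of dimension $n$ is a triple $(X,B,H)$. Here $X$ is a smooth projective $n$-fold, $H$ is a very ample class, and $B$ is a set of nonzero effective curve classes closed under taking nonzero effective summands. We require that all curves with class in $B$ lie in a Zariski open set $U$ with $c_1(U)=0$ in $H^2(U,\mathbb Q)$. A Calabi–Yau manifold gives a datum with $U=X$. We prove the theorems for all data.

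For a function $F\colon B\to\mathbb Q$, put $(\Psi^kF)(\beta)=\sum_{k\beta'=\beta}F(\beta')$. An operator $1+\sum_{k\ge2}a_k\Psi^k$ with $a_k\in\mathbb Z$ has an inverse of the same form.

Let $J_2(m)$ be the number of surjections $\mathbb Z^2\to\mathbb Z/m$, so that $\sum_{m\mid k}J_2(m)=k^2$. Since $N=\sum k^{-1}\Psi^kr$, we have
$$R=\sum_kk\,\Psi^kr=\sum_m\frac{J_2(m)}m\,\Psi^mN.\tag{2}$$
Formula (1) says that $r=\sum_k\Psi^kn_1+C/24$. It is therefore equivalent to
$$\sum_k\sigma(k)\,\Psi^kn_1=R-\frac1{24}\sum_kk\,\Psi^kC.\tag{3}$$

### 2.2. Tree integrals

Let $\Gamma$ be a tree with legs and with vertex degrees $h_v\ge0$, not all zero. Vertices of degree zero must be at least trivalent. For classes $\beta_v\in B\cup\{0\}$ with $H\cdot\beta_v=h_v$, let $\overline M_\Gamma(X,\beta_\bullet)$ be the space of genus zero stable maps glued according to $\Gamma$.

A *tree integral* is the integral over $[\overline M_\Gamma(X,\beta_\bullet)]^{\rm vir}$ of a monomial in the classes $\psi$, $\mathrm{ev}^*H$ and $\mathrm{ev}^*c_i(X)$ at the legs and half-edges.

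Choose a multiplicity $k_v\ge1$ for each vertex with $h_v>0$. Summing a tree integral over all $\beta_\bullet$ with $\sum k_v\beta_v=\beta$ gives a function of $\beta$. We say that this function has *degree* $\sum k_vh_v$ and *size* $\sum k_v^2$.

A *universal expression* is a $\mathbb Q$-linear combination of such functions, finite in each degree, whose coefficients do not depend on the datum. The operators $\Psi^k$ preserve universal expressions.

**Lemma 2.1.** *For $n=5$, the Pandharipande–Zinger number $C_\beta$ is a universal expression.*

*Proof.* This uses only the shape of the rules in [PZ, §1.2 and §2]. The rules involve an auxiliary divisor, which we take to be ample. They are homogeneous in it, so we may take it to be $H$.

The initial data are the numbers $n_{0,\beta}$, which are Möbius transforms of primary invariants. Each rule expresses a count as a linear combination of terms of two kinds:

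- earlier counts, whose class arguments add up, with nonnegative integer multiplicities, to the given arguments;
- products of two earlier counts, contracted by the Künneth decomposition of the diagonal.

The coefficients depend only on $H$-degrees. The uncontracted insertions needed for $C_\beta$ are monomials in $H$ and the Chern classes. A case distinction such as $\beta_2>\beta_1$ only says that the arguments of a term are effective. A case such as $\beta_1=\beta_2$ gives a term in which one argument is used twice.

By the splitting axiom, a Künneth contraction of tree integrals is a tree integral. The lemma follows by induction along the recursion. ∎

### 2.3. A normal form in dimension five

Let $n=5$ and $c_i=c_i(X)$. Define $a_\beta\in H^4(X,\mathbb Q)$ by $\int_Xa_\beta\gamma=\langle\gamma\rangle_\beta$. Put
$$\begin{aligned}
y_1(\beta)&=\big(\langle H^3\rangle_\beta,\langle Hc_2\rangle_\beta,\langle c_3\rangle_\beta,\langle H^2,H^2\rangle_\beta,\langle H^2,c_2\rangle_\beta,\langle c_2,c_2\rangle_\beta\big)\in\mathbb Q^6,\\
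y_2(\beta_1,\beta_2)&=\Big(\textstyle\int_XHa_{\beta_1}a_{\beta_2},\langle a_{\beta_1},H^2\rangle_{\beta_2},\langle a_{\beta_2},H^2\rangle_{\beta_1},\langle a_{\beta_1},c_2\rangle_{\beta_2},\langle a_{\beta_2},c_2\rangle_{\beta_1}\Big)\in\mathbb Q^5,\\
y_3(\beta_1,\beta_2,\beta_3)&=\langle a_{\beta_1},a_{\beta_3}\rangle_{\beta_2}\in\mathbb Q .
\end{aligned}$$

**Lemma 2.2.** *Every tree integral is a linear combination of coordinates of vectors $y_t(\beta'_1,\dots,\beta'_t)$, where the $\beta'_i$ arise by writing each nonzero $\beta_v$ as a sum of one or more classes in $B$. The coefficients depend only on the decorated tree, the pattern of the splitting, and the degrees $H\cdot\beta_i'$.*

*Proof.* Monomials containing $c_1$ contribute zero, because the evaluation maps land in $U$.

Apply the splitting axiom. At vertices of nonzero class, add markings by the divisor equation for $H$, and lower the powers of $\psi$ by the topological recursion relation. Vertices of class zero give multiples of $\int_X$. Induction on the total power of $\psi$ leaves contractions, along trees, of primary invariants of nonzero classes.

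At each junction of such a contraction, $s\ge1$ invariants are paired with the push-forward of a monomial $\gamma$ in $H,c_2,\dots,c_5$ under the diagonal $X\to X^s$. Working inwards from the leaves, we see that only even cohomology contributes. The complex degrees of the $s$ insertions add up to $5(s-1)+\deg\gamma$.

A primary invariant of nonzero class vanishes unless all its insertions have degree at least 1 and $\sum(\deg\gamma_i-1)=2$. In particular all degrees are at most 3, so $s\le2$. If $s=2$, the two degrees are either $2,3$ with $\gamma=1$, or $3,3$ with $\gamma=H$.

Remove the insertions $H$ by the divisor equation. Each invariant then has one insertion of degree 3 or two insertions of degree 2. The possible contractions are exactly the coordinates listed above. ∎

A *type* is a sequence $\theta=((k_1,h_1),\dots,(k_t,h_t))$ of pairs of positive integers, with $t\le3$, taken up to reversal. We fix a representative of each type. Its degree is $\sum k_ih_i$ and its size is $|\theta|=\sum k_i^2$. Call $\theta$ *symmetric* if $t\ge2$ and it equals its reverse. Put $\epsilon_\theta=2$ in that case, and $\epsilon_\theta=1$ otherwise.

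For a linear form $\ell$, required to be invariant under reversal if $\theta$ is symmetric, put
$$[\theta,\ell](\beta)=\frac1{\epsilon_\theta}\sum_{\substack{\sum k_i\beta_i=\beta\\ H\cdot\beta_i=h_i}}\ell\big(y_t(\beta_1,\dots,\beta_t)\big).$$
By Lemma 2.2, every universal expression can be written as $\sum_\theta[\theta,\ell_\theta]$. This rewriting never lowers the size of a term, and it raises the size whenever a class is split.

## 3. The Kawasaki formula

### 3.1. The stacks

We use two kinds of moduli stack $M$. Write $\pi$ and $f$ for the universal curve and map, and $\pi_!=R\pi_*$.

**(a)** $M=\overline M_{1,0}(X,\beta)$, in any dimension.

**(b)** Let $n=5$ and let $\theta$ be a type. Consider chains $\Sigma=\Sigma_1\cup\dots\cup\Sigma_t$ of pointed genus zero stable maps of classes $\beta_i$, with $H\cdot\beta_i=h_i$ and $\sum k_i\beta_i=\beta$. Let $M=M_\theta(\beta)$ be their moduli stack, divided by reversal if $\theta$ is symmetric.

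In case (b), the following K-theory classes are called *basic*.

- For $t=1$: $\ \mathcal O$, $\ \det\pi_!f^*T_X$, $\ \pi_!\omega_\pi^{-1}$ and $\pi_!f^*\Omega_X$.
- For $t=2$: $\ \mathcal O,L_1,L_2,\mathcal D_1,\mathcal D_2$. Here $L_i$ is the cotangent line of $\Sigma_i$ at the gluing point, and $\mathcal D_i=\det\pi_{i!}f^*T_X$ is the determinant of cohomology on $\Sigma_i$. If $\theta$ is symmetric, take $\mathcal O,\ L_1L_2,\ \mathcal D_1\mathcal D_2$ instead.
- For $t=3$: $\ \mathcal O$.

For a basic class $\mathcal E$, define the integer
$$K_{\theta,\mathcal E}(\beta)=\chi\big(M_\theta(\beta),\mathcal O^{\rm vir}\otimes\mathcal E\big).$$

All these stacks are proper Deligne–Mumford quotient stacks with equivariant embeddings in smooth schemes; see [GP, Appendix A]. The virtual Kawasaki formula [To; RS, §1] states that
$$\chi(M,\mathcal O^{\rm vir}\otimes\mathcal E)=\int_{[IM]^{\rm vir}}\frac{\mathrm{ch}_g(\mathcal E)\ \mathrm{td}(T^{\rm fix})}{\mathrm{ch}_g\big(\Lambda_{-1}(T^{\rm mov})^\vee\big)}.\tag{4}$$
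Here $IM$ is the inertia stack, with tautological automorphism $g$ and with the fixed part of the obstruction theory. The classes $T^{\rm fix}$ and $T^{\rm mov}$ are the fixed and moving parts of the virtual tangent bundle. Finally, $\mathrm{ch}_g(\mathcal E)=\sum_\zeta\zeta\,\mathrm{ch}(\mathcal E_\zeta)$, summed over the eigenvalues of $g$.

### 3.2. Quotient curves

Let $\mathfrak M_{p,d}$ be the smooth Artin stack of prestable genus $p$ curves whose components carry weights in $\mathbb Z_{\ge0}$ with sum $d>0$, the components of weight zero being stable [Co].

Weighting components by $H$-degree maps $M$ to a smooth stack $\mathfrak N$, with relative obstruction theory $(\pi_!f^*T_X)^\vee$. In case (a), $\mathfrak N=\mathfrak M_{1,d}$. In case (b), $\mathfrak N$ is the corresponding stack of weighted chains.

A point of $IM$ is a map $f\colon\Sigma\to X$ together with a finite order automorphism $g$ of $\Sigma$ such that $fg=f$. Then $f$ factors through the nodal curve $\Sigma/g$. Give each component of $\Sigma/g$ the total weight above it, divided by the degree of $\Sigma\to\Sigma/g$ over it.

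Let $\mathfrak J$ be the stack of pairs $(\Sigma,g)$, with $\Sigma\in\mathfrak N$ and $g$ of finite order, satisfying the open condition that these weights are integers. It is smooth, since the deformations of $(\Sigma,g)$ are the invariant deformations of $\Sigma$.

Contracting the unstable weight zero components of $\Sigma/g$ gives a weighted curve $\overline\Sigma$ of genus
$$p=\dim H^0(\omega_\Sigma)^g .$$
In characteristic zero these constructions work in families and commute with base change. On each component of $\mathfrak J$ they define a morphism $\rho$ to some $\mathfrak M_{p,\bar d}$. It is of Deligne–Mumford type, because $\Sigma\to\overline\Sigma$ is a stable map.

An invariant map $f$ on $\Sigma$ with the given weights is the same as a stable map $\bar f$ on $\overline\Sigma$, and $(\pi_!f^*T_X)^g=\pi_!\bar f^*T_X$. Hence
$$IM\ \text{ is open and closed in }\ \mathfrak J\times_{\mathfrak M_p}\overline M_{p,0}(X),\tag{5}$$
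and $[IM]^{\rm vir}$ is defined, relative to $\mathfrak J$, by the pulled-back obstruction theory.

### 3.3. Quotients of genus one

**Lemma 3.1.** *In case (a), with $\mathcal E=\mathbb E^j$ for any $j$, the part of $IM$ with $p=1$ contributes $R_\beta$ to (4).*

*Proof.* Let $\mathfrak F$ be a component of $\mathfrak J$ with $p=1$.

Suppose first that the generic $\overline\Sigma$ is singular. Since $\mathfrak F$ is normal, $\rho$ factors through the normalization $\mathfrak S$ of the closure of a boundary stratum of $\mathfrak M_{1,\bar d}$. The stack $\mathfrak S$ is smooth. As $\overline M_{1,0}(X)$ has virtual dimension zero, its base change to $\mathfrak S$ has negative virtual dimension, and so has zero virtual class.

The map $\mathfrak F\to\mathfrak S$ is a morphism of Deligne–Mumford type between smooth stacks, so it defines a virtual pull-back. By (5) and functoriality of virtual pull-backs [Ma, §4], the virtual class over $\mathfrak F$ is the pull-back of the one over $\mathfrak S$. It therefore vanishes.

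Suppose now that the generic $\overline\Sigma$ is smooth. A component of $\Sigma$ dominates it, and so has geometric genus one. Any other components form rational trees of weight zero, which stability excludes. Thus $\Sigma$ is smooth and $g$ is a translation, say of order $m$.

At every point of $\mathfrak F$, the action is then free away from the nodes and preserves their branches. Indeed, a nontrivial power of $g$ that fixed a smooth point, or exchanged the branches of a node, would have fixed points on nearby smooth fibres. The nodes are balanced, since they can be smoothed equivariantly. Conversely, every such action can be smoothed.

For given $m$, these components therefore form the stack of connected admissible $\mathbb Z/m$-covers. It is proper and quasi-finite over $\mathfrak M_{1,d/m}$ [ACV]. Its degree is $J_2(m)/m$, since a smooth genus one curve has $J_2(m)$ connected $\mathbb Z/m$-torsors, each with $m$ automorphisms. By Costello's push-forward formula [Co, HW], its virtual class has degree
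$$\frac{J_2(m)}m(\Psi^mN)(\beta).$$

Every eigenspace of the virtual tangent bundle has rank zero. For the part coming from $\mathfrak N$, this can be checked at a smooth curve, where translations act trivially on $H^0(T_\Sigma)$ and $H^1(T_\Sigma)$. For $\pi_!f^*T_X$, the ranks are $n$ times those for $\pi_!\mathcal O$, because $T_X$ has degree zero on every component. These vanish too, since $g$ acts trivially on $\mathbb E$.

So the integrand in (4) has constant term 1. Summing over $m$ and using (2) gives $R_\beta$. ∎

### 3.4. Quotients of genus zero

We use Oprea's theorem [Op] that the rational cohomology of $\overline M_{0,m}(\mathbb P^n,d)$ is tautological. That is, it is spanned by push-forwards, under gluing and forgetful maps, of monomials in $\psi$-classes and evaluation classes.

**Lemma 3.2.** *Let $\mathcal E=\mathcal O$ in case (a), and let $\mathcal E$ be basic in case (b). The part of $IM$ with $p=0$ contributes a universal expression to (4).*

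*Proof.* **Step 1: comparison with projective space.** Choose a finite morphism $X\to P=\mathbb P^n$ under which $\mathcal O(1)$ pulls back to $H$. Since $\overline M_{0,0}(P)$ is unobstructed, the map $\overline M_{0,0}(X)\to\overline M_{0,0}(P)$ has a perfect relative obstruction theory. Let $v^!$ be its virtual pull-back [Ma]. For every tree $\Gamma$, the base change of $\overline M_\Gamma(P)$ is $\overline M_\Gamma(X)$, and
$$v^![\overline M_\Gamma(P)]=[\overline M_\Gamma(X)]^{\rm vir}.$$

Form the stack $M$ with target $P$, and let $I$ be a component of its inertia stack with $p=0$. In each degree there are finitely many such components, and they do not depend on $X$. The stack $I$ is proper. It is smooth, because $H^1(\overline\Sigma,\bar f^*T_P)=0$. By (5), its preimage in the inertia stack for $X$ is
$$I\times_{\overline M_{0,0}(P)}\overline M_{0,0}(X),$$
with virtual class $v^![I]$.

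Let $\Gamma$ be the dual tree of the generic $\overline\Sigma$ on $I$. Choose a smooth projective variety $Z$ with a generically finite surjection to $I$, such that $Z\to\overline M_{0,0}(P)$ lifts to $\overline M_\Gamma(P)$. After dividing by the degree of $Z\to I$, we may replace $I$ by $Z$.

For a component $c$ of the generic $\Sigma$, put $k(c)=1$ in case (a), and $k(c)=k_i$ if $c\subset\Sigma_i$ in case (b). For a vertex $v$ of $\Gamma$ of positive weight, put
$$k_v=\sum_{c\text{ over }v}\deg(c\to v)\,k(c).\tag{6}$$
Over $\overline M_\Gamma(X,\beta_\bullet)$, the total class is then $\beta=\sum k_v\beta_v$.

**Step 2: the integrand.** Each eigenspace occurring in (4) is built from classes pulled back from $Z$ and from classes $\pi_!(\bar f^*\mathcal T\otimes\mathcal F)$. Here $\pi\colon\overline\Sigma\to Z$ is the family of stabilized quotients, and $\mathcal T$ is $T_X$ or $\Omega_X$. The $\pi$-perfect complex $\mathcal F$ is an eigen-summand of the derived push-forward to $\overline\Sigma$ of $\mathcal O_\Sigma$, $\mathcal O_{\Sigma_i}$ or $\mathcal O_{\Sigma_1\sqcup\Sigma_2}$.

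Such a class has rank $n\chi(\mathcal F)$, which is independent of $X$. The integrand is therefore a linear combination, independent of $X$, of products
$$z\cdot\prod_{b=1}^s\mathrm{ch}_{j_b}\,\pi_!(\bar f^*\mathcal T_b\otimes\mathcal F_b),\qquad z\in A^*(Z).$$

By bivariant Riemann–Roch [FM; Fu, §18.3], $\mathcal F$ has a bivariant class $\tau(\mathcal F)$ for $\pi$ such that
$$\mathrm{ch}\,\pi_!(\mathcal V\otimes\mathcal F)\cap x=\pi_*\big(\mathrm{ch}(\mathcal V)\cap\tau(\mathcal F)(x)\big).$$
This holds after any base change, for any vector bundle $\mathcal V$ and any cycle class $x$. Apply it $s$ times and commute the classes $\tau(\mathcal F_b)$ with $v^!$. The integral becomes a sum of terms
$$\deg\Big(\prod_b\mathrm{ev}_b^*\mathrm{ch}_{i_b}(T_X)\cap v^!\xi\Big),\tag{7}$$
where $\xi$ is a cycle class on the $s$-th fibre power of $\overline\Sigma\to Z$, independent of $X$.

**Step 3: tree integrals.** Push $\xi$ forward to the $s$-th fibre power of the universal curve over $\overline M_\Gamma(P)$. This fibre power receives a proper surjection from $\bigsqcup\overline M_{\Gamma'}(P)$, where $\Gamma'$ runs over the ways of adding $s$ legs to $\Gamma$. With rational coefficients we can lift $\xi$ along this surjection. So we may assume that $\xi$ lives on the smooth proper stack $\overline M_{\Gamma'}(P)$. Then (7) depends only on its cohomology class.

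The evaluation maps $\overline M_{0,m}(P,h)\to P$ are smooth proper fibre bundles over a simply connected base. By Deligne's degeneration theorem, they satisfy the hypothesis of the Leray–Hirsch theorem. Induction on the number of vertices shows that $H^*(\overline M_{\Gamma'}(P),\mathbb Q)$ is generated by classes from the vertex factors.

These classes are tautological, by Oprea's theorem (or Keel's, in degree zero). Since $v^!$ commutes with proper push-forward, (7) is a linear combination of tree integrals on refinements of $\Gamma$, with coefficients independent of $X$.

The coefficients are a priori complex. The total contribution is rational, by (4) and Lemma 3.1. So we may apply a $\mathbb Q$-linear projection $\mathbb C\to\mathbb Q$ to the coefficients. ∎

### 3.5. Proof of Theorem B

The modular forms of weights 4 and 6 give sections of $\mathbb E^4$ and $\mathbb E^6$ on $\mathfrak M_{1,d}$ with no common zero. To construct them, choose a local section in the smooth locus of the curve, stabilize, and pull back from $\overline M_{1,1}$. The result is independent of the section on the dense locus of smooth curves, and hence everywhere.

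The Koszul complex of these two sections gives $(1-\mathbb E^4)(1-\mathbb E^6)=0$ in K-theory. Let $\mathcal E$ be the polynomial in $\mathbb E$ appearing in part (a). Then $(1-\mathbb E)^2\mathcal E=0$.

Where $p=0$, the automorphism $g$ acts nontrivially on $\mathbb E$. There $\mathrm{ch}_g(1-\mathbb E)$ is invertible, so $\mathrm{ch}_g(\mathcal E)=0$. By Lemma 3.1, the part with $p=1$ contributes $24R_\beta$. This proves the formula in (a), and inverting $\sum k\Psi^k$ gives $24r_\beta\in\mathbb Z$.

The formula in (b) follows from Lemmas 3.1 and 3.2. By (a), $24\mathsf T$ is integer-valued. For the last assertion, define $C$ by $\sum k\Psi^kC=-24\mathsf T$ and use (3). ∎

From now on $n=5$, and $C_\beta$ and $n_{1,\beta}$ denote the Pandharipande–Zinger numbers.

**Lemma 3.3.** *Each $K_{\theta,\mathcal E}$ is a universal expression of the form*
$$K_{\theta,\mathcal E}=[\theta,\ell_{\theta,\mathcal E}]+\sum_{|\theta'|>|\theta|}[\theta',\ell_{\theta'}].$$

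*Proof.* It is universal by Lemma 3.2.

For $g=1$, the tree $\Gamma$ is the chain itself, with multiplicities $k_i$. Terms in which a class is split have larger size. The other terms have type $\theta$. This is clear for $t\le2$. For $t=3$, the virtual dimension is zero and the integral is $y_3$ itself.

Now let $g\ne1$. The leaves of the dual tree of $\Sigma$ have positive weight, and components of weight zero have at least three nodes. So $g$ cannot fix every component of positive weight pointwise. Hence $\Sigma\to\Sigma/g$ has degree at least 2 over some component of positive weight. By (6),
$$\sum_vk_v^2>\sum_{c\text{ of positive weight}}k(c)^2\ge|\theta|.\qquad ∎$$

## 4. The models

### 4.1. Construction

A model of rank $t$ is a datum in which $B$ consists of the nonzero $\mathbb Z_{\geq0}$-combinations of independent classes $\alpha_1,\dots,\alpha_t$. The models are constructed as follows.

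**Rank one.** Let $S$ be a smooth projective surface. Let $V,W$ be rank two bundles with $\det V\otimes\det W\cong K_S$. Let $U$ be the total space of $\mathcal O(-1)\otimes W$ over the bundle of lines $\mathbb P(V)$, and let $X$ be its projective completion.

Then $K_U$ is trivial, and $U\to S$ is a bundle of resolved conifolds. Let $\alpha=\alpha_1$ be the fibre class of $\mathbb P(V)\to S$. The reduced connected curves with class in $B$ are these fibres. They are parametrized by $M_\alpha=S$.

**Ranks $t=2,3$.** Let $Y$ be a smooth projective fourfold with trivial canonical bundle, and let $A$ be a line bundle on $Y$. Let $D_1,\dots,D_{t+1}$ be smooth connected divisors with normal crossings.

Compactify the total space of $A$ to a $\mathbb P^1$-bundle. Blow up $D_1$ inside the zero section, then $D_2$ inside the proper transform of the zero section, and so on. Call the result $X$. Let $U$ be the complement of the proper transforms of the zero and infinity sections.

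Let $x$ be a fibre coordinate on $A$ and $z_i$ a local equation for $D_i$. Put $x_i=x/(z_1\cdots z_i)$ and $w_i=1/x_i$. Locally over $Y$, the set $U$ is covered by the charts
$$U_i=\{x_{i-1}w_i=z_i\}\subset Y\times\mathbb A^2,\qquad1\le i\le t+1 .$$
The product of $dx/x$ with a volume form on $Y$ trivializes $K_U$.

A fibre of $X\to Y$ is a chain of rational curves, with one node for each $D_i$ through the base point. For $i<j$, the subchain between nodes $i$ and $j$ has class $e_i-e_j$, where $e_i$ is the exceptional curve class of the $i$-th blow-up. Put $\alpha_i=e_i-e_{i+1}$.

A curve with class in $B$ is vertical and misses the two sections. So the reduced connected curves with class in $B$ are exactly these subchains. Those of class $\beta=\alpha_i+\dots+\alpha_{j-1}$ are parametrized by the smooth surface $M_\beta=D_i\cap D_j$. They sweep out a smooth threefold, with equations
$$x_{i-1}=z_j=0\ \text{ in }U_i,\qquad z_i=z_j=0\ \text{ in }U_l\ \ (i<l<j),\qquad z_i=w_j=0\ \text{ in }U_j.\tag{8}$$
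In all ranks, put $M_\beta=\emptyset$ for the remaining classes $\beta\in B$.

**Polarizations.** Given positive integers $h_i$, each model has a relatively very ample class of degree $h_i$ on $\alpha_i$. Twisting by a class from the base gives a very ample $H$ with $H\cdot\alpha_i=h_i$. We may then replace $H$ by $H+\eta$, where $\eta$ is pulled back from any very ample class on the base. This does not change degrees on $B$.

### 4.2. The models are ideal

The rational curves with class in $B$ have the following properties.

1. Each irreducible curve is embedded, with normal bundle $\mathcal O^2\oplus\mathcal O(-1)^2$.
2. All incidence conditions between distinct irreducible curves are transverse.
3. The total space of each family embeds in $X$. Where two irreducible curves meet, neither is tangent to the threefold swept out by the family of the other.

In rank one these are clear. In higher rank, consider the component between consecutive nodes $i<j$, with coordinate $w_i$. Up to units from $Y$, its normal coordinates transform by $z_i=w_ix_{i-1}$ and $w_j=w_iz_j$. This gives (1). Properties (2) and (3) are read off from (8). In particular, the only connected configurations are chains, and a chain of $s$ curves is cut out transversally over the intersection of $s+1$ of the divisors.

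These properties give Conditions 1–4 of [PZ, §1.1]. There are no curves of positive genus with class in $B$. We can therefore use the following computation, on which the definitions of [PZ] are based.

> **Theorem** [PZ, §§1–2]. Suppose that the rational curves in a Calabi–Yau 5-fold satisfy Conditions 1–4, and that its genus one curves are smooth, super-rigid and disjoint from the other curves. Then the numbers $n_{0,\beta}(\gamma_1,\dots,\gamma_m)$ are the corresponding intersection numbers on the smooth compact surface $M_\beta$ of embedded genus zero curves. Moreover $C_\beta=\int_{M_\beta}(2c_2-c_1^2)$, and $n_{1,\beta}$ is the number of genus one curves of class $\beta$.

For a given $\beta$, the proof uses only the diagonal class of $X$ and a neighbourhood of the curves whose class is an effective summand of $\beta$. The Calabi–Yau condition is needed only on that neighbourhood. The theorem thus applies to the classes in $B$, and on every model
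$$n_{1,\beta}=0,\qquad C_\beta=\int_{M_\beta}(2c_2-c_1^2),\qquad n_{0,\beta}(c_2(X),c_2(X))=\int_{M_\beta}\big(\pi_*f^*c_2(X)\big)^2.\tag{9}$$

Let $\delta\subset M_\beta$ be the divisor of reducible curves. Grothendieck–Riemann–Roch gives $c_1(\pi_!f^*T_X)=-\pi_*f^*c_2(X)$. The canonical class of the stack of genus zero prestable curves is $-2\delta$. Hence
$$\pi_*f^*c_2(X)=K_{M_\beta}+2\delta .\tag{10}$$

### 4.3. Triangularity

Given a type $\theta$ of length $t$, consider the rank $t$ models with $H\cdot\alpha_i=h_i$. Put $\alpha_\theta=\sum k_i\alpha_i$. Let $Z=S$ if $t=1$, and $Z=D_1\cap\dots\cap D_{t+1}$ otherwise.

**Lemma 4.1.** *On these models:*

1. *$[\theta,\ell](\alpha_\theta)=\ell\big(y_t(\alpha_1,\dots,\alpha_t)\big)$;*
2. *$[\theta',\ell'](\alpha_\theta)=0$ whenever $\theta'\ne\theta$ and $|\theta'|\ge|\theta|$;*
3. *$K_{\theta,\mathcal E}(\alpha_\theta)=\chi(Z,\mathcal E)$.*

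*Proof.* Suppose $\sum_jk'_j\beta_j=\alpha_\theta$, and write $\beta_j=\sum_ib_{ij}\alpha_i$. The matrix $(b_{ij})$ has nonnegative integer entries and no zero row or column. Therefore
$$|\theta|=\sum_i\Big(\sum_jb_{ij}k'_j\Big)^2\ge\sum_jk_j'^2\sum_ib_{ij}^2\ge\sum_jk_j'^2 .$$
Equality holds only if $(b_{ij})$ is a permutation matrix.

If $t=3$, curves of classes $\alpha_1$ and $\alpha_3$ are disjoint. So only the orderings with $\alpha_2$ in the middle contribute. This proves (1) and (2).

It also shows that $M_\theta(\alpha_\theta)$ is the space of chains of classes $\alpha_1,\dots,\alpha_t$. By Section 4.2, this space is $Z$ and it is unobstructed. This proves (3). ∎

### 4.4. Integrality on models

Let $F$ assign a function on $B$ to each model. We say that $F$ is *integral on models* if the following conditions hold.

**(i)** Its values are integers, and they are unchanged when $H$ is replaced by $H+\eta$.

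**(ii)** For each $k$ and $h$, on the rank one models with $H\cdot\alpha=h$, the value $F(k\alpha)$ is a fixed integer combination of
$$\chi(\mathcal O_S),\qquad K_S^2,\qquad c_2(\mathrm{End}\,V),\qquad c_2(V\otimes W).\tag{11}$$

**Lemma 4.2.** *The functions $\chi(\overline M_{1,0}(X,\beta),\mathcal O^{\rm vir})$ and $K_{\theta,\mathcal E}$ are integral on models.*

*Proof.* Condition (i) is clear.

In a rank one model, $U\to S$ is the bundle of resolved conifolds associated with a principal bundle for the group
$$G=(GL_2\times GL_2)/\{(s,s^{-1}):s\in\mathbb C^*\}.$$
Each stack $M$ in question is the associated bundle whose fibre is the same moduli stack for the resolved conifold.

The virtual structure sheaf relative to $S$ is associated with the $G$-equivariant virtual structure sheaf of that fibre. In genus zero it equals $\mathcal O^{\rm vir}$. In genus one, $\mathcal O^{\rm vir}$ is its product with $\Lambda_{-1}(\mathbb E\otimes\Omega_S)$. Both statements follow from the sequence
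$$0\to T_{U/S}\to T_U\to T_S\to0$$
and functoriality of virtual structure sheaves [Le, Qu].

By the same sequence, the basic classes come from $G\times GL_2$-equivariant classes on the fibre, where $GL_2$ is the structure group of $T_S$. Pushing forward to $S$, we find that the invariant equals $\chi(S,\mathcal R)$. Here $\mathcal R$ is associated with a virtual representation of $G\times GL_2$ that does not depend on $S,V,W$.

The irreducible representations of $G$ are twists of $\mathrm{Sym}^aV\otimes\mathrm{Sym}^bW$ with $a\equiv b\pmod2$. So the representation ring of $G$ is generated by $V\otimes W$, $\mathrm{End}\,V$, $\mathrm{End}\,W$ and $(\det V\det W)^{\pm1}$. The first Chern classes of these bundles and of $T_S$ are integer multiples of $K_S$. Their second Chern classes lie in the integer span of (11), because
$$c_2(\mathrm{End}\,W)=2c_2(V\otimes W)-c_2(\mathrm{End}\,V)-3K_S^2,\qquad c_2(T_S)=12\chi(\mathcal O_S)-K_S^2 .$$
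Both properties pass to sums, differences and tensor products, so they hold for $\mathcal R$. Condition (ii) now follows from Riemann–Roch:
$$\chi(\mathcal R)=\mathrm{rk}(\mathcal R)\chi(\mathcal O_S)+\tfrac12c_1(\mathcal R)\big(c_1(\mathcal R)-K_S\big)-c_2(\mathcal R).\qquad ∎$$

## 5. The transfer theorem

**Theorem 5.1.** *Let $F$ be a universal expression in dimension five that is integral on models. Then, in each degree, $F$ is an integer combination of the $K_{\theta,\mathcal E}$. In particular, $F$ takes integer values on every datum.*

*Proof.* Fix a degree, and write the part of $F$ of that degree as $\sum[\theta,\ell_\theta]$. Choose $\theta$ of least size with $\ell_\theta\ne0$. On the models of Section 4.3, Lemmas 3.3 and 4.1 give
$$\ell_\theta\big(y_t(\alpha_\bullet)\big)=F(\alpha_\theta),\qquad\ell_{\theta,\mathcal E}\big(y_t(\alpha_\bullet)\big)=\chi(Z,\mathcal E).\tag{12}$$

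We claim that $\ell_\theta$ is an integer combination of the forms $\ell_{\theta,\mathcal E}$.

Granting this, subtract the same combination of the $K_{\theta,\mathcal E}$ from $F$. The difference is integral on models, by Lemma 4.2. By Lemma 3.3, its $\theta$-term is zero and its other terms of size at most $|\theta|$ are unchanged. There are finitely many types of each degree, so repeating this step proves the theorem. It remains to prove the claim.

**Case $t=3$.** Take $Y=E^4$ for an elliptic curve $E$, with the four coordinate divisors. Then $Z$ is a point, so $y_3=\chi(\mathcal O_Z)=1$. The claim follows from (i) and (12).

**Case $t=1$.** On $Z=S$, the basic classes are
$$\mathcal O,\qquad K_S^{-1},\qquad\mathrm{End}\,V-\mathcal O,\qquad\Omega_S-\mathcal O+(V\otimes W)^\vee .$$
With $\chi=\chi(\mathcal O_S)$, their Euler characteristics are
$$\chi,\qquad\chi+K_S^2,\qquad3\chi-c_2(\mathrm{End}\,V),\qquad4K_S^2-7\chi-c_2(V\otimes W).$$
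These have the same integer span as (11). By (ii) and (12), $\ell_\theta$ agrees with an integer combination of the $\ell_{\theta,\mathcal E}$ on all the vectors $y_1(\alpha)$. So it suffices to show that these vectors span $\mathbb Q^6$.

By (12), the four numbers (11) are linear forms in $y_1(\alpha)$. So are
$$\langle H^2,c_2\rangle_\alpha=\pi_*(H^2)\cdot K_S\qquad\text{and}\qquad\langle H^2,H^2\rangle_\alpha=(\pi_*H^2)^2 .$$
We show that these six functions on models are linearly independent.

Take $S=\mathbb P^2$, $V=\mathcal O(a)\oplus\mathcal O(-a)$ and $W=\mathcal O(b)\oplus\mathcal O(-3-b)$. Replacing $H$ by $H+\eta$ adds $2h_1\eta$ to $\pi_*H^2$. So the last two functions have degrees one and two in $\eta$, and cannot occur in a linear relation. Next,
$$c_2(\mathrm{End}\,V)=-4a^2,\qquad c_2(V\otimes W)=18-b^2-(3+b)^2-2a^2,$$
so these two cannot occur either. Finally, $(\chi,K_S^2)$ equals $(1,9)$ on $\mathbb P^2$ and $(1,8)$ on $\mathbb P^1\times\mathbb P^1$. This proves independence.

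**Case $t=2$.** Here $Z=D_1\cap D_2\cap D_3$ is a curve. Put $d_0=\deg A|_Z$ and $d_i=D_i\cdot Z$. Let $\lambda_i=\deg L_i$ and $\kappa_i=\deg\mathcal D_i$, and let $\nu$ be the degree of $\mathrm{ev}^*H$ at the gluing point.

These five numbers are tree integrals up to sign, since $c_1(\mathcal D_i)=-\pi_{i*}f^*c_2(X)$. The classes $\alpha_i$ cannot be split. So Lemma 2.2 expresses the five numbers as linear forms in $y_2(\alpha_1,\alpha_2)$. If $h_1=h_2$, we can choose the forms so that reversal exchanges $\lambda_1$ with $\lambda_2$, and $\kappa_1$ with $\kappa_2$.

At the gluing point, the two branches have coordinates $x/z_1$ and $z_1z_2/x$. Also $\mathcal D_i$ is the anticanonical bundle of $M_{\alpha_i}=D_i\cap D_{i+1}$. With adjunction, this gives
$$\lambda_1=d_1-d_0,\qquad\lambda_2=d_0-d_1-d_2,\qquad\kappa_1=-d_1-d_2,\qquad\kappa_2=-d_2-d_3,$$
$$\chi(\mathcal O_Z)=-\tfrac12(d_1+d_2+d_3)=\tfrac12(\kappa_1+\kappa_2-\lambda_1-\lambda_2).$$
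In particular $\lambda_1,\lambda_2,\kappa_1,\kappa_2$ have the same integer span as $d_0,\dots,d_3$.

Consider the following models, with the three divisors taken in any order. A "coordinate divisor" is the pull-back of a point from an elliptic curve factor $E$.

| $Y$ | Divisors | $A$ | $(d_0;d_1,d_2,d_3)$ |
|---|---|---|---|
| $E^4$ | three coordinate divisors | the fourth coordinate divisor | $(1;0,0,0)$ |
| (genus two Jacobian) $\times E^2$ | theta divisor and two coordinate divisors | trivial | $(0;2,0,0)$ |
| (quintic threefold) $\times E$ | two hyperplane sections and a coordinate divisor | trivial | $(0;5,5,0)$ |

These vectors generate the lattice
$$\Lambda=\{d\in\mathbb Z^4:\ d_1+d_2+d_3\text{ is even}\}.$$
Replacing $H$ by $H+\eta$ changes $\nu$ and none of the $d_i$. Hence the vectors $y_2(\alpha_1,\alpha_2)$ span $\mathbb Q^5$, and $\lambda_1,\lambda_2,\kappa_1,\kappa_2,\nu$ form a basis of the linear forms on $\mathbb Q^5$.

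By (i), the form $\ell_\theta$ does not involve $\nu$ and is integral on $\Lambda$. It is therefore an integer combination of $\lambda_1,\lambda_2,\kappa_1,\kappa_2$ and $\chi(\mathcal O_Z)$.

If $\theta$ is symmetric, both $\ell_\theta$ and $\chi(\mathcal O_Z)$ are invariant under reversal. In that case $\ell_\theta$ is an integer combination of $\lambda_1+\lambda_2$, $\kappa_1+\kappa_2$ and $\chi(\mathcal O_Z)$.

Since $\deg\mathcal E=\chi(\mathcal E)-\chi(\mathcal O_Z)$ for a line bundle $\mathcal E$ on $Z$, the claim follows from (12). ∎

### Proof of Theorem A

Put
$$F=\mathsf T+\frac1{24}\sum_kk\,\Psi^kC .$$
This is a universal expression, by Lemma 2.1 and Theorem B(b). By (3), on every datum,
$$\sum_k\sigma(k)(\Psi^kn_1)(\beta)=\chi\big(\overline M_{1,0}(X,\beta),\mathcal O^{\rm vir}\big)-F(\beta).\tag{13}$$

On the models, the left side vanishes by (9). So $F$ is integral on models, by Lemma 4.2. By Theorem 5.1, $F$ takes integer values on every datum.

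The right side of (13) is therefore always an integer. Inverting $\sum\sigma(k)\Psi^k$ gives $n_{1,\beta}\in\mathbb Z$. ∎

The proof expresses $n_{1,\beta}$ as an integer combination of Euler characteristics of coherent sheaves on moduli spaces of stable maps.

### Proof of Theorem C

The function
$$F'(\beta)=\tfrac1{24}C_\beta+\tfrac18n_{0,\beta}(c_2(X),c_2(X))$$
is a universal expression. On a model, write $K=K_{M_\beta}$. Then (9), (10) and Riemann–Roch give
$$F'(\beta)=\int_{M_\beta}\Big(\frac{2c_2(M_\beta)-K^2}{24}+\frac{(K+2\delta)^2}8\Big)=\chi\big(M_\beta,\mathcal O(-\delta)\big).$$
On a rank one model, this equals $\chi(\mathcal O_S)$ for $\beta=\alpha$ and zero otherwise. So $F'$ is integral on models, and by Theorem 5.1 it is integer-valued on every datum.

Finally,
$$r+\tfrac18n_0(c_2,c_2)=\sum_k\Psi^kn_1+F',$$
which is integer-valued by Theorem A. These integers are the negatives of the exponents in the product expansion of the series in Theorem C. ∎

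## 6. A remark on dimension six

For $n\le5$, the number $C_\beta$ is a virtual value of $\int_{M_\beta}(2c_{n-3}-c_1c_{n-4})$. Pandharipande and Zinger expect a formula of this shape in higher dimensions. Such a formula needs a correction term already for lines on a general octic sixfold.

Let $M$ be the threefold of lines, and let $\mathcal N$ be the normal bundle of the universal line. For the class $\beta$ of a line, $N_\beta=-\frac1{24}\int c_4(\mathcal N)$. In K-theory, $\mathcal N=T_M+\mathcal W(-1)$, where $\mathcal W$ is a class of rank two on $M$. Expanding gives
$$24N_\beta=\int_M(2c_3-c_1c_2)-\int_Mc_3(\mathcal W).$$
By Porteous's formula, the last integral counts the lines whose normal bundle contains $\mathcal O(1)$. There are $133430226944$ of these [PZ, §1.1], and this number is not divisible by 3. So the uncorrected formula would make $n_{1,\beta}$ non-integral.

Theorem B determines $C_\beta$ modulo 24 in every dimension. For $n\ge6$, it remains open which integer lift makes $n_{1,\beta}$ an actual count of elliptic curves.
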